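\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fa}{\mathfrak{a}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\Pic}{Pic}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\begin{document}
\title[Picard ranks of Gorenstein Fano varieties]{Gorenstein Fano varieties have Picard ranks logarithmic in their degrees}
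\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Picard rank of a Gorenstein Fano variety with canonical singularities is at most a polynomial in its dimension and in the logarithm of its anticanonical degree. We assume neither $\Q$-factoriality nor a group action. In particular, K-semistable Gorenstein Fano varieties have Picard ranks polynomial in the dimension. Without the Gorenstein condition these ranks can be exponential.
\end{abstract}
\maketitle

\section{Introduction}

We work over $\mathbb C$. A \emph{Gorenstein Fano variety} is a projective variety $X$ with canonical singularities such that $-K_X$ is an ample Cartier divisor. In each dimension $n$ these varieties are bounded \cite{KMM,HMX}, so their Picard ranks $\rho_X$ are bounded too. It is a long-standing problem to determine how this bound grows with $n$.

For smooth $X$, products of del Pezzo surfaces suggest $\rho_X\le 9n/2$; see \cite{Deb}. This holds for $n\le4$ \cite{MM,Cas24}. The generalized Mukai conjecture, proved in \cite{OAI}, gives $\rho_X\le n$ when the pseudo-index is at least two, but says nothing in pseudo-index one.

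For singular $X$, the known bounds need low dimension \cite{DN} or many symmetries. The inequality $\rho_X\le 2n$ is due to Casagrande \cite{Cas06} for $\Q$-factorial toric $X$, to Gagliardi and Hofscheier \cite{GH} for $\Q$-factorial spherical $X$, and to He and Nill \cite{HN} for all toric $X$. General estimates for the Betti numbers of an embedded variety, such as \cite{LV}, are polynomial in the degree, and give bounds at least exponential in $n$. To our knowledge, no subexponential bound has appeared even in the K\"ahler--Einstein case. We show that the degree enters only through its logarithm.

\begin{theorem}\label{main}
There is an absolute constant $c$ such that every Gorenstein Fano variety $X$ of dimension $n$ satisfies
\[
\rho_X\le c\,n^{38}\bigl(n+\log (-K_X)^n\bigr).
\]
\end{theorem}

\begin{corollary}\label{cor}
Let $X$ be a Gorenstein Fano variety of dimension $n$, with global log canonical threshold $\alpha$. With absolute implied constants:
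\begin{enumerate}
\item if $X$ is K-semistable, then $\rho_X=O(n^{40})$;
\item $\rho_X=O\bigl(n^{39}(1+\log(n/\alpha))\bigr)$;
\item if $X$ is smooth, then $\rho_X=O(n^{41})$.
\end{enumerate}
\end{corollary}

Theorem \ref{main} and Corollary \ref{cor}(1) fail for log terminal Fano varieties that are not Gorenstein (Example \ref{ex}). We have not optimized the exponents, and we do not obtain a linear bound. Gorenstein Fano varieties can have doubly exponential degree, so a polynomial bound in $n$ alone for all of them remains open.

Here is an outline. Call a rational curve \emph{short} if its anticanonical degree is at most $4n$. To a point $y$ we attach the cone $\cM(y)$ of curve classes that are nonnegative on all effective divisors avoiding $y$. We find a special point $x$ for which $\cM(x)$ is comparable to the whole cone of curves. The main work is to show that a class in $\cM(x)$ loses a definite fraction of its degree after a few short curves are subtracted, and that the remainder can be brought back to $\cM(x)$ with a small error. By iteration, every curve class is close to the span of polynomially many short curves. B\'ezout's theorem bounds the number of classes of short curves, and a comparison of volumes then bounds $\rho_X$. The origins of the techniques are discussed in Section \ref{origin}.

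\medskip
{\bfseries Declaration.} This paper was written by an AI system and has not been refereed.

\section{Preliminaries}

Throughout, $X$ is a Gorenstein Fano variety of dimension $n\ge2$ (the case $n=1$ is trivial), and
\[
L=-K_X,\qquad v=L^n,\qquad m_0=(n+1)^2,\qquad M=2nm_0.
\]
Divisors on $X$ are $\Q$-Cartier $\Q$-divisors, and numerical and $\Q$-linear equivalence agree for them. Subvarieties are irreducible. For $\beta\in N_1(X)$ put $\deg\beta=L\cdot\beta$. The cones and norms below are rational polyhedral, so we may and do work with rational classes.

\subsection{Cones attached to subvarieties}

The ring $\bigoplus_{D\in\Pic X}H^0(X,D)$ is finitely generated \cite{BCHM}. Let $E_1,\dots,E_r$ be the divisors of a set of homogeneous generators. For a subvariety $Z$, let $\cC(Z)\subset N^1(X)$ be the cone of classes of effective divisors not containing $Z$. It is generated by the $E_i$ not containing $Z$, and it contains the nef cone. Let $\cM(Z)\subset N_1(X)$ be the dual cone.

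If $Z'\subseteq Z$, then $\cM(Z)\subseteq\cM(Z')$, and equality holds when $Z'$ is a general point of $Z$. The class of a family of irreducible curves covering $Z$ lies in $\cM(Z)$. Moreover,
\[
\beta\in\cM(Z)\iff Z\subseteq Z(\beta):=\bigcap_{E_i\cdot\beta<0}E_i .
\]
We write $\fa_\beta=\sum_{E_i\cdot\beta<0}\cO_X(-E_i)$ for the ideal defining $Z(\beta)$.

Put $\|D\|=\min\{t: tL\pm D\text{ are nef}\}$, and give $N_1(X)$ the dual norm. On the cone of curves, $\|\beta\|=\deg\beta$. For a closed convex cone $\cM\subset N_1(X)$,
\begin{equation}\label{dual}
\dist(\beta,\cM)=\max\{-D\cdot\beta: D\in\cM^\vee,\ \|D\|\le1\}.
\end{equation}

\begin{defi}
A \emph{ray} of $\cM(Z)$ is a class $\ell$ of degree one spanning an extremal ray. It is \emph{transverse} if, for some Cartier divisor $P$ in the facet $\cC(Z)\cap\ell^\perp$, the system $|P|$ induces a generically finite map on $Z$. Otherwise it is \emph{tangent}.
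\end{defi}

If $Z$ is a point, all rays are transverse. If $Z=X$, all rays are tangent.

\subsection{Log canonical centers}

Let $\Delta\ge0$. A subvariety $W$ is an \emph{lc center} of $\Delta$ if $(X,\Delta)$ is lc at the generic point of $W$, and $W$ is the center of a divisor of log discrepancy zero. We also count $X$ as an lc center of $\Delta=0$. We use the following results.

\begin{enumerate}
\item[(F1)] The system $|m_0L|$ is free and separates points \cite[5.8, 5.9]{Kol97}.
\item[(F2)] If $G$ is Cartier and $G+L-\Delta$ is ample, then $\cO_X(G)\otimes\cJ(\Delta)$ has no higher cohomology (Nadel vanishing). By (F1) and Castelnuovo--Mumford regularity, $\cO_X(G+nm_0L)\otimes\cJ(\Delta)$ is then globally generated \cite[\S9.4]{Laz}.
\item[(F3)] On an lc pair, an intersection of lc centers is a union of lc centers. If the pair is projective and $-(K_X+\Delta)$ is ample, any two lc centers meet \cite{Amb}.
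\item[(F4)] For nonzero ideals on $X$, $\cJ((\sum\fa_i)^t\mathfrak b^u)=\sum_{\sum\lambda_i=t}\cJ(\prod\fa_i^{\lambda_i}\cdot\mathfrak b^u)$, where $\lambda_i\ge0$ \cite{Tak}, \cite[Corollary 2]{JM}.
\item[(F5)] Let $Y$ be projective and klt, and let $U$ be the normalization of an lc center of $(Y,\Delta)$. There are classes $\Delta^*$ arbitrarily close to $\Delta$, and divisors $\Theta\ge0$ on $U$, with $(K_Y+\Delta^*)|_U\sim_\Q K_U+\Theta$. This is tie breaking followed by Kawamata's subadjunction \cite[8.7.1, 8.6.1]{Kol07}.
\item[(F6)] Let $H$ be nef on a smooth projective variety $Y$, and let $\Gamma$ be a curve with $K_Y\cdot\Gamma<0$. Through every point of $\Gamma$ passes a rational curve $C$ with $H\cdot C\le2\dim Y\,(H\cdot\Gamma)/(-K_Y\cdot\Gamma)$ (Miyaoka--Mori; see \cite[II.5.8]{Kol96}).
\item[(F7)] If $H,P$ are nef on a projective $d$-fold and $H^d>d\,H^{d-1}P$, then $H-P$ is big (Siu; see \cite[2.2.15]{Laz}).
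\end{enumerate}

We apply (F3) also to pairs involving a power of an ideal, by replacing it with a general $\Q$-divisor.

\begin{lemma}\label{product}
Let $\Theta\ge0$, $t\in\Q_{\ge0}$ and $\fa_\beta\ne0$. If $W$ is an lc center of $(X,\Theta,\fa_\beta^t)$, then it is an lc center of $\Theta+\Delta$ for some $\Delta\ge0$ with $\Delta\cdot\beta\le0$. If $t>0$, we can take $\Delta\cdot\beta<0$.
\end{lemma}

\begin{proof}
Consider the divisors $\Delta=\sum\lambda_iE_i$, summed over $E_i\cdot\beta<0$, with $\lambda_i\ge0$ and $\sum\lambda_i=t$. By (F4), for each $\varepsilon>0$ one of the divisors $(1-\varepsilon)(\Theta+\Delta)$ is klt at the generic point of $W$. By compactness, some $\Theta+\Delta$ is lc there. These $\lambda$ form a rational polytope, so we may take $\lambda$ rational. Every valuation $w$ satisfies $w(\Delta)\ge t\,w(\fa_\beta)$, so $W$ is an lc center of $\Theta+\Delta$.
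\end{proof}

\begin{lemma}\label{special}
There is a point $x\in X$ with the following property. If $D\ge0$ avoids $x$ and $L-D\in\cC(x)$, then $(X,\frac1{n+1}D)$ is lc.
\end{lemma}

\begin{proof}
Consider the lc centers $V$ of lc pairs $(X,\Delta)$ with $\Delta\equiv tL$ and $t\le\operatorname{codim}V/(n+1)$. One of them is $X$. Choose $V$ of smallest dimension, and $x\in V$.

After enlarging $D$, we may assume $D\equiv L$. Suppose that $D/(n+1)$ is not lc, and let $u<1/(n+1)$ be maximal with $\Delta+uD$ lc. This pair has an lc center $V'\subseteq\operatorname{Supp}D$. Since $t+u<1$, (F3) gives an lc center in $V\cap V'$. It misses $x$, so it has smaller dimension than $V$. This contradicts the choice of $V$.
\end{proof}

We fix such a point $x$. The lemma applies in particular to every $D\ge0$ avoiding $x$ with $\|D\|\le1$.

\begin{lemma}\label{count}
The number $\nu$ of numerical classes of short curves on $X$ satisfies $\log \nu=O\bigl(n^4(n\log n+\log v)\bigr)$.
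\end{lemma}

\begin{proof}
By (F1) and a general projection, $X$ maps homeomorphically onto a variety $\bar X\subset\PP^{2n+1}$ of degree $q\le m_0^nv$. As a set, $\bar X$ is cut out by forms of degree $q$. Morphisms $\PP^1\to\bar X$ of degree $e$ are parametrized by an open subset of an algebraic set in $\mathbb C^{(2n+2)(e+1)}$ defined by equations of degree $q$. By B\'ezout's theorem, it has at most $q^{(2n+2)(e+1)}$ irreducible components. These morphisms lift continuously to $X$, and the homology class of the lift is constant on each component. Short curves have $e\le4nm_0$.
\end{proof}

\begin{example}\label{ex}
Let $n\ge4$ be even, and let $\Sigma$ be the set of $\sigma\in\{\pm1\}^n$ with coordinate sum zero. The vectors $\pm e_j$ and $\sigma/(n-1)$ generate a lattice in $\frac1{n-1}\Z^n$ on which the coordinate sum is integral. So they are primitive. The polytope
\[
\{u: |u_j|\le1,\ \langle u,\sigma\rangle\ge-(n-1)\text{ for }\sigma\in\Sigma\}
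\]
is a cube with $\binom n{n/2}$ disjoint corners cut off. It is simple and centrally symmetric. It is therefore the anticanonical polytope of a $\Q$-factorial toric Fano variety, which is K\"ahler--Einstein by \cite{BB} and hence K-semistable. Its Picard rank is $n+\binom n{n/2}$, while its degree is at most $(n+1)^n$ by \cite{Liu}.
\end{example}

\section{Upper bound of Picard ranks}

\subsection{Rays along a log canonical center}

The first lemma uses in an essential way that $L$ is Cartier.

\begin{lemma}\label{level}
Let $\Delta\ge0$.
\begin{enumerate}
\item If $y$ is an isolated point of the non-klt locus of $\Delta$, then $\Delta\in\cC(y)$.
\item If $\Delta$ is lc at $y$, then $\Delta+ML\in\cC(y)$.
\item If $W$ is an lc center of $\Delta$ and $\ell$ is a transverse ray of $\cM(W)$, then $\Delta\cdot\ell\ge0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Suppose $\Delta\cdot\ell<0$ for a ray $\ell$ of $\cM(y)$. Take a Cartier divisor $P$ far inside the facet $\cC(y)\cap\ell^\perp$. Then $P-\Delta$ is interior to $\cC(y)$, so $P-\Delta-E$ is ample for some $E\ge0$ avoiding $y$. Apply (F2) to $G=P-L$ and $\Delta+E$. Since $y$ is isolated in the cosupport of $\cJ(\Delta+E)$, the divisor $P-L$ has a section not vanishing at $y$. This is impossible, as $(P-L)\cdot\ell=-1$.

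(2) Let $A_y\equiv m_0L$ be the average of many general members of $|m_0L|$ through $y$. By (F1), the base ideal of these members is supported at $y$, and its log canonical threshold is at most $n$. So (1) applies to $\frac12\Delta+nA_y$.

(3) Take $P$ as in the definition of a transverse ray. Add $\dim W$ general members of $|P|$ to $\Delta$; this does not change $\Delta\cdot\ell$. By Bertini's theorem on a log resolution, a general point $y\in W$ at which these members meet is now an lc center of $\Delta$. Then (1) applies to $(1-\varepsilon)\Delta+\varepsilon'A_y$, for suitable $\varepsilon'$ tending to zero with $\varepsilon$. As $\cM(y)=\cM(W)$, we get $\Delta\cdot\ell\ge0$ in the limit.
\end{proof}

For $N\in\cC(W)$, fix a sufficiently divisible $k$. The restriction of $|kN|$ to $W$ has a free moving part $kP$ on a smooth birational model of $W$. We call $P$ the \emph{moving part} of $N$.

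\begin{lemma}\label{tangent}
Let $W$ be an lc center of $\Delta$. Let $N_1,\dots,N_j\in\cC(W)$, $j\ge0$, have moving parts $P_1,\dots,P_j$ on a smooth model $\widetilde W$. Suppose that a tangent ray $\ell$ of $\cM(W)$ satisfies $(\Delta+\sum N_i)\cdot\ell<\frac12$. Then $\widetilde W$ is covered by a family of rational curves $C$ with
\[
H\cdot C\le2n,\qquad\text{where } H=\tfrac12L+\textstyle\sum P_i .
\]
In particular, $W$ is covered by short curves.
\end{lemma}

\begin{proof}
Take $Q$ in the relative interior of the facet $\cC(W)\cap\ell^\perp$. By finite generation, the effective cone is a finite union of closed chambers, each with a single ample model on its interior \cite{HK,BCHM}. Choose a full-dimensional chamber that contains $Q$ and meets the interior of $\cC(W)$, and let $X\dashrightarrow X'$ be its model. This is a birational contraction, and an isomorphism at the generic point of $W$. The transform $D'$ of a $\Q$-Cartier divisor $D$ is $\Q$-Cartier, because the chamber spans $N^1(X)$. The divisor $Q'$ is semiample and has the same sections as $Q$. Finally, $X'$ is klt, as one sees by pushing forward a klt member of $|L|_\Q$.

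Let $U$ be the normalization of the transform of $W$. Since $\ell$ is tangent, the morphism defined by $Q'$ has positive-dimensional general fibers on $U$. Let $\Gamma$ be a general complete intersection curve in a component of such a fiber. These curves cover $U$ and avoid any given subset of codimension two. The functional $D\mapsto D'\cdot\Gamma$ is nonzero, lies in $\cM(W)$, and vanishes on $Q$. Hence it is a positive multiple of $\ell$.

By assumption, $(K_X+\Delta+\frac12L+\sum N_i)\cdot\ell<0$. So (F5), which is not needed if $W=X$, gives
\[
-K_U\cdot\Gamma>\bigl(\tfrac12L'+\textstyle\sum N_i'\bigr)\cdot\Gamma\ge H\cdot\Gamma .
\]
The second inequality holds because $H$ is a sum of moving parts of the transformed linear systems. Now apply (F6) on a resolution of $U$ and of these systems that is an isomorphism near $\Gamma$. We obtain a rational curve of $H$-degree at most $2n$ through a very general point. By countability, one family of such curves is covering.
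\end{proof}

\subsection{Subtracting short curves}

We first show that a class in some $\cM(y)$ can be shortened if it is far from $\cM(x)$.

\begin{prop}\label{far}
Let $\beta\in\cM(y)$ for a point $y$, and let $\delta=\dist(\beta,\cM(x))$. One can subtract from $\beta$ a nonnegative combination of at most $n$ short curves to obtain a class $\beta'$, lying in $\cM(y')$ for some point $y'$, with
\[
\deg\beta'\le\deg\beta-\frac{\delta}{(n+1)M}.
\]
\end{prop}

\begin{proof}
Assume $\delta>0$, so that $\emptyset\ne Z(\beta)\ne X$. By \eqref{dual} and Lemma \ref{special}, there is an lc pair $(X,\Theta_0)$ with $\Theta_0\cdot\beta=-\delta/(n+1)$. Let $t\ge0$ be maximal with $(X,\Theta_0,\fa_\beta^t)$ lc, and let $V_0\subseteq Z(\beta)$ be a minimal lc center. Put $\beta_0=\beta$.

Suppose that $(X,\Theta_i,\fa_\beta^t)$ is lc near $V_i$, that $V_i$ is a minimal lc center, and that $\beta_i\in\cM(V_i)$. Stop if $V_i$ is not covered by short curves; this includes the case of a point. Otherwise let $C_i$ belong to a covering family of short curves, and take $b_i\ge0$ maximal with
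\[
\beta_{i+1}:=\beta_i-b_iC_i\in\cM(V_i).
\]
There is an effective divisor $F_i$ not containing $V_i$ with $F_i\cdot\beta_{i+1}=0$ and $F_i\cdot C_i>0$. In particular, $F_i$ meets $V_i$. Put $\Theta_{i+1}=\Theta_i+c_iF_i$, where $c_i$ is maximal such that the pair stays lc near $V_i$. By (F3), there is a minimal lc center $V_{i+1}\subseteq V_i\cap F_i$, and $\beta_{i+1}\in\cM(V_{i+1})$.

The process stops at some $k\le n$. By Lemma \ref{product}, $V_k$ is an lc center of $\Theta_k+\Delta$ with $\Delta\ge0$ and $\Delta\cdot\beta\le0$. The divisor $\Theta_k+\Delta$ is nonnegative on the transverse rays of $\cM(V_k)$ by Lemma \ref{level}(3), and on the tangent rays by Lemma \ref{tangent}. Using $F_i\cdot\beta_{i+1}=0$, we obtain
\[
0\le(\Theta_k+\Delta)\cdot\beta_k=(\Theta_0+\Delta)\cdot\beta-\sum_{i<k}b_i\,(\Theta_i+\Delta)\cdot C_i .
\]
Let $y'\in V_k$ be general. Each $\Theta_i+\Delta$ is lc at $y'$, and $C_i\in\cM(y')$. So $(\Theta_i+\Delta)\cdot C_i\ge-M\deg C_i$ by Lemma \ref{level}(2). Therefore $M\sum b_i\deg C_i\ge\delta/(n+1)$, and $\beta'=\beta_k$ works.
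\end{proof}

For a class in $\cM(x)$ itself, we locate a subvariety to which a large part of it is tangent.

\begin{lemma}\label{part}
Let $\beta\in\cM(x)$ have degree one. There are a divisor $\Delta\ge0$, an lc center $W\ni x$ of $\Delta$, and a nonnegative combination $\gamma$ of tangent rays of $\cM(W)$, such that
\[
\deg\gamma\ge1/n,\qquad\Delta\cdot\gamma\le0,\qquad\beta-\gamma\in\cM(x).
\]
\end{lemma}

\begin{proof}
Let $\beta_1=\beta$, and let $W_1$ be a component of $Z(\beta_1)$ through $x$. Given a component $W_i$ of $Z(\beta_i)$, write $\beta_i=\gamma_i+\beta_{i+1}$, where $\gamma_i$ and $\beta_{i+1}$ are nonnegative combinations of the tangent and of the transverse rays of $\cM(W_i)$, respectively.

If $W_i=X$, then $\beta_{i+1}=0$, and we put $\Delta_i=0$. Otherwise $W_i$ is an lc center of $\fa_{\beta_i}^t$ for some $t>0$. By Lemma \ref{product}, it is an lc center of a divisor $\Delta_i$ with $\Delta_i\cdot\beta_i<0$. Lemma \ref{level}(3) gives $\Delta_i\cdot\beta_{i+1}\ge0$, so $\Delta_i\cdot\gamma_i<0$. In particular, $W_i$ is not a point.

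The same argument shows that $W_i\neq X$ is not a component of $Z(\beta_{i+1})$, since $\beta_{i+1}$ has no tangent part. So if $\beta_{i+1}\ne0$, we continue with a component $W_{i+1}\supsetneq W_i$ of $Z(\beta_{i+1})$. Thus $\beta=\sum\gamma_i$ with at most $n$ terms, all in $\cM(x)$. Take a term of largest degree.
\end{proof}

Put $R=2(n+1)M+1$ and $\Lambda=8R$. Let $m$ be the least positive integer with $2^m>(1+16n^2\Lambda m)^n$, and put $b=1/(4n^3m)$. Then $\Lambda=O(n^4)$ and $m=O(n\log n)$.

\begin{prop}\label{near}
Let $\beta\in\cM(x)$ have degree one. There is a short curve $C$ such that
\[
\dist\Bigl(\beta-bC,\ \cM(x)+\sum_{y\in C}\cM(y)\Bigr)\le\frac b{4\Lambda}.
\]
\end{prop}

\begin{proof}
Only finitely many distinct cones occur in the sum. Suppose that the statement fails. By \eqref{dual}, for every short curve $C$ there is a class $D$, whose stable base locus avoids $\{x\}\cup C$, with $\|D\|\le1$ and $b\,D\cdot C>D\cdot\beta+b/(4\Lambda)$. Since $D\cdot\beta\ge0$, the multiple $N_C=2n^2D/(D\cdot C)$ satisfies
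\begin{equation}\label{NC}
N_C\cdot C=2n^2,\qquad\|N_C\|\le8n^2\Lambda,\qquad N_C\cdot\beta<2n^2b .
\end{equation}

Take $\Delta,W,\gamma$ from Lemma \ref{part}, and let $d=\dim W$. We choose classes $N_1,\dots,N_m$ among the $N_C$ inductively. They lie in $\cC(x)\subseteq\cC(W)$. Let $P_i$ be their moving parts, and put $H_j=\frac12L+P_1+\dots+P_j$.

Suppose that $N_1,\dots,N_j$ are chosen, with $0\le j<m$. As $\beta-\gamma\in\cM(x)$,
\[
(\Delta+N_1+\dots+N_j)\cdot\gamma<2n^2bm=\frac1{2n}\le\frac12\deg\gamma .
\]
So Lemma \ref{tangent} applies to one of the rays in $\gamma$. It gives a covering family of short curves of $H_j$-degree at most $2n$. Pick a member $C$, and put $N_{j+1}=N_C$. The base locus of $N_{j+1}$ misses $C$, hence also the general member. So the general member has $P_{j+1}$-degree $2n^2$, and $H_j-\frac1nP_{j+1}$ is not big. By (F7), $H_j^d\le H_j^{d-1}P_{j+1}$, and therefore $H_{j+1}^d\ge2H_j^d$.

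It follows that $H_m^d\ge2^mH_0^d>0$. On the other hand, by \eqref{NC} the class $(1+16n^2\Lambda m)H_0-H_m$ is pseudo-effective. Comparing volumes gives $2^m\le(1+16n^2\Lambda m)^d$, which contradicts the choice of $m$.
\end{proof}

\subsection{Proof of the main result}

\begin{proof}[Proof of Theorem \ref{main}]
Put
\[
\delta=\frac b{8\Lambda},\qquad k=\Bigl\lceil\frac{2M}\delta\Bigr\rceil,\qquad\theta=\frac\delta{16nk},\qquad\kappa=\frac{\delta\theta}{2(n+1)M}.
\]
Then $k\ge nm_0$, $\kappa\le b/2$, and $1/\kappa=O(n^{32}\log^3n)$.

\smallskip
{\bfseries One round.} We claim that every $\beta\in\cM(x)$ of degree one can be written as $\beta=u+\beta'+e$, where $\beta'\in\cM(x)$ and, for some integer $t\ge1$, the class $u$ is a combination of at most $nt$ short curves and
\begin{equation}\label{round}
\deg\beta'\le1-t\kappa,\qquad\|e\|\le(1-\deg\beta')/\Lambda .
\end{equation}

By Proposition \ref{near}, up to an error of norm at most $b/(4\Lambda)$, the class $\beta-bC$ is the sum of a class in $\cM(x)$ and of finitely many pieces $\beta_y\in\cM(y)$, for distinct points $y\in C$. Their total degree is at most one. Let $\sigma$ be the sum of the pieces of degree less than $\theta$. We show that
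\begin{equation}\label{small}
\dist\bigl(\sigma,\cM(x)+\cM(C)\bigr)\le\delta .
\end{equation}

Let $D\ge0$ avoid $x$, not contain $C$, and satisfy $\|D\|\le1$. By (F2), the sheaf $\cO_X((k+nm_0)L)\otimes\cJ(kD)$ is globally generated. It has a section not vanishing identically on $C$. So $kD$ fails to be klt at no more than $4n(k+nm_0)\le8nk$ points of $C$. At these points, the pieces of $\sigma$ satisfy $D\cdot\beta_y\ge-\theta$. At the other points, Lemma \ref{level}(2) gives $D\cdot\beta_y\ge-(M/k)\deg\beta_y$. Thus $D\cdot\sigma\ge-8nk\theta-\delta/2=-\delta$, and \eqref{small} follows from \eqref{dual}.

Replace $\sigma$ by a nearest point of $\cM(x)+\cM(C)$. Apart from a class in $\cM(x)$, there are now at most $1+1/\theta\le2/\theta$ pieces, each in the cone of some point. Apply Proposition \ref{far} to each piece repeatedly, as long as its distance from $\cM(x)$ exceeds $\delta\theta/2$. Each application subtracts at most $n$ short curves and lowers the total degree by at least $\kappa$. So this ends, say after $t-1$ applications in all. Replace each piece by a nearest point of $\cM(x)$, and let $\beta'\in\cM(x)$ be the resulting sum.

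The total error has norm at most $b/(4\Lambda)+2\delta=b/(2\Lambda)$. Hence $\deg\beta'\le1-b/2-(t-1)\kappa$, which gives \eqref{round}.

\smallskip
{\bfseries Iteration.} Repeat the round, rescaled by the current degree, until the degree is at most $1/\Lambda$. By \eqref{round}, the errors add up to at most $1/\Lambda$. A round multiplies the degree by at most $\exp(-t\kappa)$, and $t\kappa\le1$. So the numbers $t$ add up to at most $(1+\log\Lambda)/\kappa$. Put
\[
S=\{\beta\in\cM(x):\deg\beta\le1\},\qquad s=\lceil n(1+\log\Lambda)/\kappa\rceil=O(n^{33}\log^4n).
\]
We have shown that every point of $S$ is within $2/\Lambda$ of the span of at most $s$ short curves. This extends to real points, as there are finitely many such spans.

\smallskip
{\bfseries Comparison of volumes.} The polar of $\conv(S\cup-S)$ consists of the classes $D$ with $L\pm D\in\cC(x)$. For such $D$, Lemma \ref{special} shows that both classes $(L\pm D)/(2n+2)$ have lc representatives. By Lemma \ref{level}(2), the classes $L\pm D+2(n+1)ML$ are nef, that is, $\|D\|\le R$. Dually, the unit ball $B$ of $N_1(X)$ lies in $R\conv(S\cup-S)$.

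So every point of $B$ is within $2R/\Lambda=1/4$ of the span of at most $2s$ short curves. There are at most $\nu^{2s}$ such spans to consider. In each, the ball of radius $5/4$ has a $\frac14$-net with at most $11^{2s}$ points. Thus $B$ is covered by $(11\nu)^{2s}$ translates of $\frac12B$, and $2^{\rho_X}\le(11\nu)^{2s}$. By Lemma \ref{count},
\[
\rho_X=O\bigl(n^{37}\log^4n\,(n\log n+\log v)\bigr)=O\bigl(n^{38}(n+\log v)\bigr).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
In case (1), $v\le(n+1)^n$ by \cite{Fuj,Liu}. In general, if $v>a^n$, then some effective $D\equiv L$ has multiplicity greater than $a$ at a smooth point. Hence $v\le(n/\alpha)^n$, which gives (2). For (3), let $X$ be smooth. It suffices to show that $\log v=O(n^2\log n)$.

We first join two distinct points $p,q$ by a connected curve of degree at most $2n$. Let $o\in X$ be very general, so that all rational curves through $o$ are free. There is a map $f:\PP^1\to X$ sending $0,1,\infty$ to $p,q,o$. If it has degree $d$, it moves in an irreducible family $T$ of such maps with $\dim T\ge d-2n$ \cite[II.3.11, IV.3.9, II.1.7]{Kol96}.

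Embed $X$ by $|hL|$. Write maps of degree $d$ sending $\infty$ to $o$ as tuples of polynomials of degree at most $hd$ with a fixed vector of top coefficients. In the product of this affine space with $\mathbb A^1$, take the closure of $\{(f(z/\tau),\tau):f\in T,\ \tau\ne0\}$. The tuple $\tau^{hd}f(z/\tau)$ converges as $\tau\to0$. So the fiber over $\tau=0$ is nonempty, and it has dimension $\dim T$.

A point of this fiber is a monic polynomial $\varphi$ times a morphism $g$ with $g(\infty)=o$. The corresponding limit of graphs in $\PP^1\times X$ consists of the graph of $g$ and, over each zero $z$ of $\varphi$, a connected curve of degree $\operatorname{ord}_z(\varphi)/h\ge1$. The curve over $0$ contains $p$ and $q$. Suppose that it has degree $d_0$ and that $\varphi$ has $j$ other zeros. Then $\deg g\le d-d_0-j$. As $g$ is free or constant, it depends on $\deg g$ parameters. So such points form a set of dimension at most $d-d_0$, and some point of the fiber has $d_0\le2n$.

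Now let $0\le D\equiv L$, and let $y,y'$ lie on an irreducible curve of degree at most $2n$. Put $\mu=\max(1,\mult_{y'}D)$. The ideal $\cJ(D/2\mu)$ is trivial at $y'$. By (F2), some section of $nm_0L$ is nonzero at $y'$ and has order greater than $\mult_y(D)/2\mu-n$ at $y$. Restricting it to the curve gives $\mult_yD\le6n^2m_0\,\mu$. Starting from a point outside $D$ and using at most $2n$ curves, we get $\mult_yD\le(6n^2m_0)^{2n}$ for every $y$. Therefore $v\le(6n^2m_0)^{2n^2}$.
\end{proof}

\subsection{Discussion of the proof}\label{origin}

Two lemmas have toric counterparts. Lemma \ref{level} corresponds to the integrality of the levels of vertices over a facet of a reflexive polytope, used in \cite{Nill,Cas06}. The point of Lemma \ref{special} plays a role similar to the special facet of \cite{Obro}; its construction is a standard use of Koll\'ar--Shokurov connectedness.

Proposition \ref{far} cuts down lc centers as Angehrn and Siu do (see \cite{Kol97}), but the cutting divisors are dictated by the curve class. Proposition \ref{near} is a quantitative relative of Wi\'sniewski's bound on the number of extremal rays of fiber type \cite{Wis}. The final comparison of volumes is a usual entropy argument for convex bodies with few vertices, as in \cite{CP}. The tuples of polynomials in the proof of Corollary \ref{cor} are the based quasi-maps of Drinfeld.

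The degree of $X$ enters the proof of Theorem \ref{main} only through Lemma \ref{count}. A bound $\exp(n^{O(1)})$ for the number of classes of short curves would therefore give a polynomial bound for all Gorenstein Fano varieties.

\end{document}
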